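\documentclass[12pt,a4paper,reqno,oneside]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Ii}{\mathbf{1}}
\newcommand{\Cov}{\mathrm{Cov}}

\title[Condensation of attractive lattice gases]{Condensation of lattice gases with arbitrary attractive interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study translation invariant lattice gases with attractive many-body interactions, without particle-hole symmetry and without conditions on the range or strength of the forces. We prove a Peierls bound at every value of the chemical potential, and deduce that the density jumps at all temperatures below a threshold which is unaffected by any further attraction.
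\end{abstract}

\maketitle

\section{Introduction}

\noindent We consider a gas on $\Zz^d$ whose energy is translation invariant and attractive: the cost of adding a particle does not increase when other particles are added. The forces may involve any number of particles and may decay arbitrarily slowly. We ask whether such a gas must condense at low temperature, and whether additional attraction can destroy the transition.

For ferromagnets with spin flip symmetry the answer is classical. The transition exists for nearest neighbour couplings in $d\ge2$ \cite{Pe} and for couplings $r^{-\alpha}$, $1<\alpha\le2$, in $d=1$ \cite{Dy,FS}. By the inequalities of Griffiths, Kelly and Sherman \cite{Gr,KS} it survives any further even ferromagnetic interaction.

A three-body attraction already breaks the symmetry, and then the point of coexistence is unknown. The theory of Pirogov and Sinai \cite{PS} locates it for short range interactions. Its extension by Park \cite{Pa} covers power laws with $\alpha>3d+1$. The multiscale contours of \cite{ABEH,ABFW} reach every $\alpha>d$, but use a symmetry between the phases; see also \cite{LL} for a recent cluster expansion with long range many-body terms. In one dimension, a transition without symmetry was obtained in \cite{Jo} for a gas with pair interactions, and an extension of Pirogov--Sinai theory is proposed as a program in \cite{CFMP}. Chessboard estimates \cite{FILS,BK} need no symmetry between the phases, but require reflection positivity.

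Some restriction is unavoidable. Coexistence is unstable under general long range perturbations \cite{DvE,So}, and an arbitrarily weak repulsion $r^{-\alpha}$ with $d<\alpha\le d+1$ suppresses the spontaneous magnetization of the Ising model \cite{BCK}. We show that a restriction on the sign is enough. Namely:

\smallskip
\noindent a) In $d\ge2$, every finite range sum of attractive terms that connects the lattice gives a jump of the density for $\beta\ge\beta_0$. The same $\beta_0$ works after adding \emph{any} attractive translation invariant energy. For the planar Ising lattice gas, the transition persists up to $80\%$ of Onsager's critical temperature.

\noindent b) In $d=1$ the same stability holds for the $1/r^2$ attraction, if the added energy is also invariant under space reflection.

\noindent c) A lattice gas of quantum oscillators with dipolar coupling, that is, with London's dispersion forces summed to all orders, condenses at low temperature for every stable value of the polarizability.
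\smallskip

The new ingredient is an inequality, Lemma \ref{lem:dom}, which plays for attractive systems the role that Gaussian domination \cite{FSS} plays for reflection positive ones. To bound the probability of a contour, we take one copy of the system for each translate of the contour, and sort the occupation variables of the copies at each site. Each oriented piece of interface then meets an opposite piece in another copy, and the two cancel. By attractiveness the rest of the energy cannot increase, and the entropy is controlled by a theorem of Rinott and Saks \cite{RS} and Aharoni and Keich \cite{AK}. That theorem was applied to partition functions of graph covers in \cite{Ru}.

The method proves that the transition exists. It does not classify the Gibbs measures, and the temperature thresholds are presumably not optimal.

\section{The model}

\noindent Let $\La=(\Zz/L\Zz)^d$. We identify $\eta\in\{0,1\}^\La$ with the set of occupied sites and write $N(\eta)=\sum_x\eta_x$. A real function $F$ on $\{0,1\}^X$, $X$ finite, is \emph{attractive} (or submodular) if
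\begin{equation}\label{eq:attr}
D_{uv}F(A):=F(A\cup\{u,v\})-F(A\cup\{u\})-F(A\cup\{v\})+F(A)\le0
\end{equation}
for all $A\subset X$ and distinct $u,v\notin A$. This is the lattice condition of \cite{FKG} for $e^{-F}$. Examples are $|\eta_x-\eta_y|$, $-\prod_{x\in X}\eta_x$, $-\prod_{x\in X}(1-\eta_x)$, concave functions of $\sum_{x\in X}\eta_x$, and their positive combinations. If $X\subset\Zz^d$, the vector $u-v$ is a \emph{bond} of $F$ when $D_{uv}F$ is not identically zero.

\begin{defin}
A \emph{core} $\Phi$ is a finite list of attractive functions $\Phi_j$ on finite sets $X_j\subset\Zz^d$, whose bonds generate the group $\Zz^d$. We denote by $\Phi_\La$ the sum of all the translates in $\La$ of all the $\Phi_j$.
\end{defin}

The Hamiltonian and the Gibbs measure are
\begin{equation}\label{eq:H}
H=\Phi_\La+U,\qquad \Pp(\eta)=\frac1Z\,e^{-\beta[H(\eta)-\mu N(\eta)]},
\end{equation}
where $U$ is any attractive and translation invariant function on $\{0,1\}^\La$. It may depend on $L$ and $\beta$, and need not come from a potential. The pressure is $p_\La(\mu)=(\beta|\La|)^{-1}\ln Z$ and the density is $\rho_\La=p_\La'$.

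Our main result is:

\begin{thm}\label{thm:main}
Let $d\ge2$ and let $\Phi$ be a core. There are positive $c,\beta_0,L_0$, depending only on $\Phi$, such that the following holds for $\beta\ge\beta_0$, $L\ge L_0$ and every $U$, with $\eps=e^{-c\beta}\le1/4$.

\noindent a) For all $\mu\in\Rr$ and $x,y\in\La$,
\begin{equation}\label{eq:lro}
\Pp(\eta_x\ne\eta_y)\le\eps .
\end{equation}
\noindent b) There is $\mu_\La$ such that $\rho_\La(\mu)\le\eps$ for $\mu\le\mu_\La-3c/|\La|$, and $\rho_\La(\mu)\ge1-\eps$ for $\mu\ge\mu_\La+3c/|\La|$.
\end{thm}

\begin{thm}\label{thm:1d}
Let $d=1$ and, with $|x-y|$ the distance in $\La$, take in \eqref{eq:H}
\[
\Phi_\La(\eta)=\sum_{\{x,y\}\subset\La}\frac{|\eta_x-\eta_y|}{|x-y|^2}.
\]
If $U$ is also invariant under $x\mapsto-x$, then a) and b) hold with absolute constants $c,\beta_0,L_0$.
\end{thm}

\noindent{\bf Remark.} Theorem \ref{thm:1d} covers all pair couplings $J(r)\ge r^{-2}$, since the excess can be included in $U$. The exponent $2$ cannot be increased \cite{Rue}.
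\smallskip

For the thermodynamic limit, suppose that $|H|\le C|\La|$ with $C$ independent of $L$. The functions $p_\La$ are convex, have slopes in $[0,1]$, and differ from $\max(\mu,0)$ by at most $C'=C+\beta^{-1}\ln2$. Hence they have locally uniform limit points, and
\begin{equation}\label{eq:tight}
\min\{\rho_\La(\mu),1-\rho_\La(\mu)\}\le 2C'/|\mu| .
\end{equation}
We say that the gas \emph{condenses} if every limit point $p$ fails to be differentiable at some $\mu$. Under b), the $\mu_\La$ are bounded by \eqref{eq:tight}, so every such $p$ has a point $\mu_c$ with
\begin{equation}\label{eq:jump}
p'(\mu_c-)\le e^{-c\beta},\qquad p'(\mu_c+)\ge1-e^{-c\beta}.
\end{equation}

\begin{corol}\label{cor:pot}
Let $d\ge2$ and let $(\Psi_X)$ be a translation invariant potential with $\sum_{X\ni0}\|\Psi_X\|_\infty/|X|<\infty$. Suppose that every $\Psi_X$ is attractive and that their bonds generate $\Zz^d$. Then the pressure satisfies \eqref{eq:jump} for all large $\beta$.
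\end{corol}

\begin{proof}
Finitely many translation classes of terms suffice to generate $\Zz^d$; take one term from each as the core. Let $U$ be the energy per period, due to the other terms, of the periodic extension of $\eta$. Then $p_\La$ converges to the pressure of $\Psi$: this is clear for finite range, and both are $1$-Lipschitz in the above norm.
\end{proof}

\noindent{\bf Remark.} The summability condition is the usual one for the existence of the pressure. If $\sum_{X\ni0}\|\Psi_X\|_\infty<\infty$, then \eqref{eq:jump} gives two translation invariant Gibbs measures at $\mu_c$, a vapour and a liquid (see \cite{Is}).
\smallskip

For the nearest neighbour core in the plane the threshold is explicit.

\begin{thm}\label{thm:plane}
Let $d=2$, $\Phi_\La(\eta)=\sum_{\langle x,y\rangle}|\eta_x-\eta_y|$ and $|U|\le C|\La|$. Then the gas condenses for every $\beta>\ln3$.
\end{thm}

\noindent For comparison, the critical point for $U=0$ is $\ln(1+\sqrt2)>0.8\ln3$.

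Finally, let each particle carry a quantum oscillator with position $q_x\in\Rr^\nu$, as in the Drude model of dispersion forces \cite{Ba,TDCS}. The oscillators are coupled by a real symmetric matrix $T$ whose $\nu\times\nu$ blocks $T_{xy}$ depend only on $x-y$, with $T_{xx}=0$. The energy of a configuration $A$ is the free energy of its oscillators:
\begin{equation}\label{eq:drude}
\begin{gathered}
H(A)=-\frac1\beta\ln\mathrm{Tr}\,e^{-\beta h_A},\\
h_A=\frac12\sum_{x\in A}(-\Delta_{q_x}+|q_x|^2)+\frac12\sum_{x,y\in A}q_x\cdot T_{xy}q_y .
\end{gathered}
\end{equation}

\begin{thm}\label{thm:drude}
Let $d\ge2$. Assume that $1+T$ is positive definite and that, in operator norm, $\|T\|\le b_0$ and $\|T_{xy}\|\ge a_0>0$ for nearest neighbours. Then a) and b) hold for \eqref{eq:drude}, with constants depending only on $d,a_0,b_0$.
\end{thm}

\noindent{\bf Remark.} The physical case is $d=\nu=3$ and $T_{xy}=\lambda(|z|^2-3z\otimes z)/|z|^5$, where $\lambda>0$ is the polarizability and $z$ is the shortest representative of $x-y$ ($L$ odd). This is a truncated Calder\'on--Zygmund kernel, so $\|T\|$ is bounded uniformly in $L$. The only restriction on $\lambda$ is therefore the stability condition $1+T>0$. The expansion of $H$ in $\lambda$ starts with London's $r^{-6}$ attraction and continues with many-body terms of both signs.
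\smallskip

Section \ref{sec:contours} introduces the contours and, for $d=1$, a coarse graining. In Section \ref{sec:proofs} we derive Theorems \ref{thm:main}, \ref{thm:1d} and \ref{thm:plane} from two Peierls bounds. These are reduced in Section \ref{sec:props} to two lemmas, which are proved in Section \ref{sec:basic}. Theorem \ref{thm:drude} is proved in Appendix \ref{app:drude}.

\section{Contours and coarse graining}\label{sec:contours}

\subsection{Contours in $d\ge2$}
Distances in this subsection are in the sup norm. Fix an integer $r\ge1$ such that $Q=[-r,r]^d$ contains every $X_j$ and, for each coordinate vector $e_i$, a path from $0$ to $e_i$ whose steps are bonds of the core. We take $L\ge16r$.

For $f:\La\to\Rr$ we denote by $\nabla f$ the function on edges $(x,x+e_i)\mapsto f(x+e_i)-f(x)$. An edge is \emph{broken} if $\nabla\eta\neq0$ on it. Two edges are \emph{close} if their distance is at most $3r$.

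\begin{defin}
A \emph{contour} $\ga$ of $\eta$ is the restriction of $\nabla\eta$, extended by zero, to a connected component of the broken edges under closeness. Its number of edges is $|\ga|$. It is \emph{small} if $16r|\ga|\le L$, and \emph{large} otherwise. A family $\Ga$ of contours is \emph{neutral} if $\sum_{\ga\in\Ga}\ga=\nabla f$ for some $f:\La\to\Rr$. We set $|\Ga|=\sum_{\ga\in\Ga}|\ga|$.
\end{defin}

\noindent{\bf P.1} {\it A small contour is neutral: $\ga=\nabla f_\ga$, where $f_\ga$ vanishes outside a cube of side $4r|\ga|$ containing the edges of $\ga$.}

Indeed, the broken edges of a plaquette belong to one contour, so $\ga$ has zero circulation around every plaquette. Its edges lie in a cube of side $4r|\ga|\le L/4$, which we may regard as a subset of $\Zz^d$. There $\ga$ is the gradient of a function. This function is constant on the complement of the cube, which is connected since $d\ge2$, and we take the constant to be zero.
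\smallskip

\noindent{\bf P.2} {\it The family of all the large contours of $\eta$ is neutral. If it is empty, then $\eta-\sum_\ga f_\ga$ is constant.}

This holds because the sum of the large contours is $\nabla(\eta-\sum_{\ga\text{ small}}f_\ga)$.

\subsection{Coarse graining in $d=1$}
We use a hierarchy of blocks in the manner of \cite{NS,DGT}. Extend $\eta$ periodically to $\Zz$ and set
\[
m_k=(k+64)^2,\qquad M_k=m_k^2,\qquad \ell_0=1,\qquad \ell_k=M_k\ell_{k-1}.
\]
A \emph{$k$-block} is an interval $[i\ell_k,(i+1)\ell_k)\cap\Zz$, and a \emph{$k$-window} is the union of two consecutive $k$-blocks. For $k\ge1$, a $k$-window consists of $(k-1)$-blocks $B_1,\dots,B_{2M_k}$. Its $i$-th \emph{subwindow} is $B_i\cup B_{i+1}$.

\begin{defin}
Let $s\in\{0,1\}$. A $0$-window has \emph{phase} $s$ if $\eta=s$ at both its sites. A $k$-window has phase $s$ if all but at most $m_k$ of its subwindows have phase $s$. A window with no phase is \emph{bad}.
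\end{defin}

\noindent{\bf P.3} {\it In each $k$-block of a $k$-window of phase $s$, the fraction of sites with $\eta\ne s$ is at most $1/32$. In particular the phase is unique, and overlapping $k$-windows cannot have opposite phases.}

In fact, at most $2m_k$ of the $B_i$ lie in no subwindow of phase $s$. By induction the fraction is at most $\sum_{j=1}^k2m_j/M_j\le1/32$.
\smallskip

\noindent{\bf P.4} {\it If a $k$-window is bad, $k\ge1$, then one of the following holds:

\noindent (i) it has two disjoint bad subwindows;

\noindent (ii) for some $i$ and $s$, its $i$-th subwindow is bad, the blocks $B_{i-a}$ lie in subwindows of phase $s$, and the blocks $B_{i+1+b}$ lie in subwindows of phase $1-s$, for all $1\le a,b<m_k$.}

Suppose that (i) fails. Some subwindow is bad, since otherwise they would all have the same phase by {\bf P.3}. Let $i$ be the index of the first one; the only other possible bad index is $i+1$. The subwindows before $i$ share a phase, and so do those after $i+1$. If the two phases were equal, or if one of the two groups had at most $m_k-2$ members, the window would have a phase. Hence (ii) holds.

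\section{Proof of Theorems \ref{thm:main}, \ref{thm:1d} and \ref{thm:plane}}\label{sec:proofs}

\noindent We rely on two bounds, valid for all $\beta>0$, $\mu$ and $U$, whose proofs are in the next section. Let $E_\Ga$ be the event that all the members of $\Ga$ are contours of $\eta$.

\begin{prop}\label{prop:peierls}
For $d\ge2$ there is $\kappa>0$, depending only on the core, such that $\Pp(E_\Ga)\le e^{-\beta\kappa|\Ga|}$ for every neutral family $\Ga$.
\end{prop}

A set $S$ of ordered pairs of distinct sites is \emph{admissible} if it never contains both $(x,y)$ and $(y,x)$. For $d=1$ we put
\[
G_S(\eta)=\sum_{(x,y)\in S}\frac{2\eta_x(1-\eta_y)-1}{|x-y|^2}.
\]

\begin{prop}\label{prop:pairs}
In the setting of Theorem \ref{thm:1d}, $\Pp(G_S\ge g)\le e^{-\beta g}$ for every admissible $S$ and every $g\in\Rr$.
\end{prop}

\subsection{The jump of the density}
We first show that a) implies b). By translation invariance,
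$\Cov(\eta_x,\eta_y)=\rho_\La(1-\rho_\La)-\frac12\Pp(\eta_x\ne\eta_y)$. When $\eps\le\rho_\La\le1-\eps$ we have $\rho_\La(1-\rho_\La)\ge3\eps/4$, so \eqref{eq:lro} gives
\[
\rho_\La'=\beta\sum_y\Cov(\eta_0,\eta_y)\ge\tfrac13\beta|\La|\,\rho_\La(1-\rho_\La).
\]
The density increases from $0$ to $1$; define $\mu_\La$ by $\rho_\La(\mu_\La)=1/2$. The function $\ln(\rho_\La/(1-\rho_\La))$ vanishes at $\mu_\La$ and has slope at least $\beta|\La|/3$ until its modulus reaches $\ln((1-\eps)/\eps)\le c\beta$. This is b).

\subsection{Proof of Theorem \ref{thm:main}}
There are at most $C_0^m$ possible contours with $m$ edges containing a given edge, with $C_0=C_0(d,r)$. Set
\[
\theta=\sum_{m\ge1}d\,(16rm)^dC_0^me^{-\beta\kappa m}.
\]
By {\bf P.1} and Proposition \ref{prop:peierls}, the probability that some small contour has $f_\ga(x)\ne0$ is at most $\theta$. By {\bf P.2} and the same proposition, the probability that there is a large contour is at most
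\[
\prod_{\ga\text{ large}}\big(1+e^{-\beta\kappa|\ga|}\big)-1\le e^\theta-1 .
\]
Here we used that $\La$ has $dL^d<d(16r|\ga|)^d$ edges when $\ga$ is large. Using {\bf P.2} once more,
\[
\Pp(\eta_x\ne\eta_y)\le2\theta+e^\theta-1\le e^{-\beta\kappa/2}
\]
for $\beta$ large. This proves a) with $c=\kappa/2$. \qed

\subsection{Proof of Theorem \ref{thm:1d}}
Consider case (ii) of {\bf P.4}. Let $S^*$ consist of the pairs with one site in some $B_{i-a}$ and the other in some $B_{i+1+b}$, $1\le a,b<m_k$, ordered so that the first site is on the side of phase $1$.

For given $a,b$ the distances lie strictly between $(a+b)\ell_{k-1}$ and $(a+b+2)\ell_{k-1}$, so the weights $|x-y|^{-2}$ vary by a factor at most $4$. By {\bf P.3}, at most $1/16$ of these pairs have $\eta_x(1-\eta_y)=0$, and they carry at most $1/4$ of the weight. Therefore
\begin{equation}\label{eq:wall}
G_{S^*}\ge\frac12\sum_{a,b=1}^{m_k-1}\frac1{(a+b+2)^2}\ge\frac12\sum_{t=2}^{m_k}\frac{t-1}{(t+2)^2}\ge\frac{\ln m_k}{32}=:g_k .
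\end{equation}

We now attach to each window a deterministic list of couples $(S,g)$, with $S$ an admissible set of pairs in the window. The list of $\{x,x+1\}$ consists of $(\{(x,x+1)\},1)$ and $(\{(x+1,x)\},1)$. The list of a $k$-window consists of:
\begin{itemize}
\item all $(S\cup S',g+g')$, with $(S,g)$ and $(S',g')$ in the lists of two disjoint subwindows;
\item all $(S\cup S^*,g+g_k)$, for the possible $i$ and $s$ in (ii), with $(S,g)$ in the list of the $i$-th subwindow.
\end{itemize}
The unions are disjoint and admissible, since the pairs of $S^*$ are too long to fit in a subwindow. By {\bf P.4}, \eqref{eq:wall} and induction, a bad window has $G_S\ge g$ for some couple in its list.

Let $u_k$ be the sum of $e^{-\beta g}$ over the list of a $k$-window. Then $u_0=2e^{-\beta}$ and
\[
u_k\le2M_k^2u_{k-1}^2+4M_km_k^{-\beta/32}u_{k-1}.
\]
Take $\beta\ge128$ so large that $2^{1-k}M_k^2u_0\le1/8$ for all $k\ge1$. By induction each term on the right is at most $u_{k-1}/4$, and $u_k\le2^{-k}u_0$.

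Let $L\ge4$ and let $n$ be the largest integer with $4\ell_n\le L$. For $k\le n$ a $k$-window embeds isometrically in $\La$. By Proposition \ref{prop:pairs} it is bad with probability at most $u_k$.

Fix $0\le x<y<L$ and let $W_k(x)$ be the $k$-window whose left block contains $x$; then $W_{k-1}(x)$ is a subwindow of $W_k(x)$. Suppose that no subwindow of $W_k(x)$ or $W_k(y)$ is bad for $1\le k\le n$. Suppose also that none of the at most $4M_{n+1}$ $n$-windows from $W_n(x)$ to $W_n(y)$ is bad. By {\bf P.3}, $W_n(x)$ has phase $\eta_x$, $W_n(y)$ has phase $\eta_y$, and the two phases agree. Thus
\[
\Pp(\eta_x\ne\eta_y)\le4\sum_{k\ge1}M_k2^{1-k}u_0\le e^{-\beta/2}
\]
for $\beta$ large. \qed

\subsection{Proof of Theorem \ref{thm:plane}}
Here we use Peierls' original contours. Orient the dual of each broken edge so that the occupied site is on its left, and turn left wherever four of them meet. This splits $\nabla\eta$ into edge-disjoint closed curves $\ga$. A curve with $|\ga|<L$ is contractible, so $\ga=\nabla f_\ga$, where $f_\ga$ is its winding number and vanishes outside its bounding box. Calling the other curves large, {\bf P.2} remains true. For these contours Proposition \ref{prop:peierls} holds with $\kappa=1$; see the end of its proof.

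At most $2\cdot3^{m-1}$ curves of length $m$ contain a given edge. Since $3e^{-\beta}<1$, the sum $\theta_R=\sum_{m>R}m^2(3e^{-\beta})^m$ tends to $0$ as $R\to\infty$. For $R\ge2$ and $L>2R$, let $\chi_x$ be the indicator of the event
\[
\eta_x-\sum_{\ga:\,|\ga|\le R}f_\ga(x)\ge1 .
\]
If $\chi_x\ne\chi_y$, there is a large curve, or a curve with $R<|\ga|<L$ winding around $x$ or $y$. As in the proof of Theorem \ref{thm:main}, this has probability $O(\theta_R)$. Fix $R$ so that it is at most $1/4$ for all $L>2R$, $\mu$, $x$, $y$.

The expectation of $\chi_0$ tends to $0$ as $\mu\to-\infty$ and to $1$ as $\mu\to+\infty$, so it equals $1/2$ at some $\mu_\La$. At that point $\Cov(\chi_x,\chi_y)\ge1/8$.

We transfer this bound to the density by an argument of Lebowitz \cite{Le}. The function $\chi_x$ depends only on the sites of $x+[-R,R]^2$. If $N_x$ is the number of particles in this square, then $N_x+\chi_x$ and $N_x-\chi_x$ are increasing. By the FKG inequality $\Cov(N_x\pm\chi_x,N_y\mp\chi_y)\ge0$. Adding the two inequalities gives $\Cov(N_x,N_y)\ge1/8$, and summing over $x,y$,
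\begin{equation}\label{eq:var}
\rho_\La(1-\rho_\La)\ge\mathrm{Var}\big(N/|\La|\big)\ge\tfrac18(2R+1)^{-4}\qquad\text{at }\mu=\mu_\La .
\end{equation}
By \eqref{eq:tight} the $\mu_\La$ are bounded. Take a subsequence along which $p_\La\to p$ and $\mu_\La\to\mu_c$. If $p$ were differentiable at $\mu_c$, the exponential Chebyshev inequality would give $N/|\La|\to p'(\mu_c)$ in probability, contradicting \eqref{eq:var}. \qed

\section{Proof of Propositions \ref{prop:peierls} and \ref{prop:pairs}}\label{sec:props}

\noindent Call a function $F$ on $\{0,1\}^X$ \emph{normalized} if $F(\emptyset)=F(X)=0$. Its Lov\'asz extension \cite{Lo} to functions $g:X\to\Rr$ is
\begin{equation}\label{eq:lov}
\hat F(g)=\int_\Rr F(\{g>t\})\,dt .
\end{equation}
It agrees with $F$ on $\{0,1\}^X$, vanishes on constants, and is unchanged when a constant is added to $g$. The extension of $|\eta_x-\eta_y|$ is $|g_x-g_y|$.

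\begin{lemma}\label{lem:norm}
Every attractive $F$ differs by an affine function from a normalized $\varphi\ge0$ such that $\varphi(\eta)>0$ whenever $\eta_u\ne\eta_v$ for some $u,v$ with $D_{uv}F\not\equiv0$.
\end{lemma}

Consider now an energy $\sum_i\varphi_i+V$ on $\{0,1\}^\La$, where the $\varphi_i$ are normalized attractive functions on sets $Y_i\subset\La$ and $V$ is attractive. A \emph{shift} is a collection $f=(f_i)$ of functions $f_i:Y_i\to\Rr$. We set
\[
Z(f)=\sum_\eta\exp\Big\{-\beta\Big[\sum_i\hat\varphi_i(\eta-f_i)+V(\eta)\Big]\Big\}.
\]

\begin{lemma}\label{lem:dom}
Let $f^1,\dots,f^n$ be shifts such that, for every $i$, the function $\sum_lf^l_i$ is constant on $Y_i$. Then
\[
\prod_{l=1}^nZ(f^l)\le Z(0)^n .
\]
\end{lemma}

The two lemmas are proved in the next section. We shall use shifts that are images of one shift $f$ under symmetries of the model. All the $Z(f^l)$ are then equal, and the conclusion $Z(f)\le Z(0)$ reads
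\begin{equation}\label{eq:dom}
\sum_\eta\Pp(\eta)\,e^{\beta\Delta_f(\eta)}\le1,\qquad
\Delta_f(\eta):=\sum_i\big[\varphi_i(\eta)-\hat\varphi_i(\eta-f_i)\big].
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:peierls}]
Apply Lemma \ref{lem:norm} to each $\Phi_j$, and let $\varphi_{j,z}$ be the translate of the result to $X_j+z$. The affine parts add up to an affine function of $N$. Together with $U-\mu N$ they form $V$, which is attractive and translation invariant.

Let $\sum_{\ga\in\Ga}\ga=\nabla f$, and regard $f$ as a shift by restricting it to each $X_j+z$. The $|\La|$ translates of $f$ add up to a constant, so \eqref{eq:dom} holds. It remains to show that $\Delta_f\ge\kappa|\Ga|$ on $E_\Ga$.

All the broken edges in a cube $Q+z$ belong to one contour. If the cube contains no edge of $\Ga$, then $f$ is constant on it, and the terms $(j,z)$ do not contribute to $\Delta_f$. Otherwise $\nabla\eta=\nabla f$ in the cube, so $\eta-f$ is constant on it and $\hat\varphi_{j,z}(\eta-f)=0$. Hence
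\begin{equation}\label{eq:gain}
\Delta_f(\eta)=\sum_{z:\ Q+z\text{ contains an edge of }\Ga}\ \sum_j\varphi_{j,z}(\eta),
\end{equation}
and all the terms are nonnegative.

Let $(x,x+e_i)$ be an edge of $\Ga$. Its endpoints are joined by a path of bonds in $Q+x$, and $\eta$ changes along one of its steps. By Lemma \ref{lem:norm}, $\varphi_{j,z}(\eta)>0$ for some $j$ and some $z$ within distance $2r$ of $x$. The cube $Q+z$ then contains a broken edge. This edge is close to $(x,x+e_i)$, so it belongs to $\Ga$ and the term appears in \eqref{eq:gain}. Each term arises in this way from at most $d(4r+1)^d$ edges. We may thus take for $\kappa$ the least positive value of the $\varphi_{j,0}$ divided by $d(4r+1)^d$.

For a neutral family of curves in the setting of Theorem \ref{thm:plane}, $\nabla f$ equals $\nabla\eta$ on the edges of $\Ga$ and vanishes elsewhere. Thus on $E_\Ga$ we have exactly $\Delta_f=\sum_{\text{edges}}(|\nabla\eta|-|\nabla\eta-\nabla f|)=|\Ga|$.
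\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pairs}]
Take $\varphi_{\{x,y\}}=|\eta_x-\eta_y|/|x-y|^2$ and $V=U-\mu N$. Let $f_{\{x,y\}}=\Ii_{\{x\}}$ if $(x,y)\in S$, and $f_{\{x,y\}}=0$ if the pair occurs in $S$ in neither order. The sum of the images of $f$ under the $2L$ translations and reflections of $\La$ is invariant under these maps. The reflection $z\mapsto x+y-z$ exchanges $x$ and $y$, so the component $\{x,y\}$ of this sum is constant. Hence \eqref{eq:dom} holds. Since
\[
|\eta_x-\eta_y|-|\eta_x-\eta_y-1|=2\eta_x(1-\eta_y)-1,
\]
we have $\Delta_f=G_S$, and the claim follows by Markov's inequality.
\end{proof}

\section{Basic estimates}\label{sec:basic}

\noindent We start with a construction of Edmonds \cite{Ed} and Lov\'asz \cite{Lo}. Let $F$ be attractive and normalized. Given a total order $\pi$ on $X$, let $P_u$ be the set of predecessors of $u$, and put
\[
w^\pi_u=F(P_u\cup\{u\})-F(P_u),\qquad w^\pi(A)=\sum_{u\in A}w^\pi_u .
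\]
Adding the points of $A$ in the order $\pi$ and using \eqref{eq:attr},
\begin{equation}\label{eq:greedy}
F(A)=\sum_{u\in A}\big[F((A\cap P_u)\cup\{u\})-F(A\cap P_u)\big]\ge w^\pi(A),
\end{equation}
with equality if $A$ is an initial segment. In particular $w^\pi(X)=0$, so
\[
\sum_uw^\pi_ug_u=\int_\Rr w^\pi(\{g>t\})\,dt\le\hat F(g),
\]
with equality if $g$ is nonincreasing along $\pi$. Thus $\hat F$ is a maximum of linear functions, and
\begin{equation}\label{eq:subadd}
\hat F(g+g')\le\hat F(g)+\hat F(g').
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:norm}]
After subtracting an affine function, we may assume that $F$ is normalized. Let $\bar w$ be the average of $w^\pi$ over all orders (the Shapley value) and $\varphi(A)=F(A)-\bar w(A)$. By \eqref{eq:greedy}, $\varphi$ is normalized and nonnegative, and $\varphi(A)=0$ only if $w^\pi(A)=F(A)$ for every $\pi$.

Suppose that $u\in A$, $v\notin A$ and $D_{uv}F(B)\ne0$. Let $\pi$ begin with $B,u,v$, and let $\pi'$ be obtained by exchanging $u$ and $v$. Then $w^{\pi'}(A)-w^\pi(A)=D_{uv}F(B)\ne0$, so $\varphi(A)>0$.
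\end{proof}

Given configurations $\eta^1,\dots,\eta^n$, let $\sigma=\sum_l\eta^l$. The \emph{sorted} configurations are $\eta^{(k)}=\Ii_{\{\sigma\ge k\}}$, $1\le k\le n$. We use the following case of the theorem of \cite{RS,AK}, which extends the four functions theorem \cite{AD}. A proof is included in Appendix \ref{app:sort}.

\begin{lemma}\label{lem:sort}
Let $F_1,\dots,F_n,G$ be positive functions on $\{0,1\}^\La$ such that $\prod_lF_l(\eta^l)\le\prod_kG(\eta^{(k)})$ for all $\eta^1,\dots,\eta^n$. Then
\[
\prod_l\sum_\eta F_l(\eta)\le\Big(\sum_\eta G(\eta)\Big)^n .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:dom}]
Fix $\eta^1,\dots,\eta^n$. By \eqref{eq:subadd}, the hypothesis on the shifts, and \eqref{eq:lov},
\begin{equation}\label{eq:key}
\sum_l\hat\varphi_i(\eta^l-f^l_i)\ge\hat\varphi_i\Big(\sigma-\sum_lf^l_i\Big)=\hat\varphi_i(\sigma)=\sum_k\varphi_i(\eta^{(k)}).
\end{equation}
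The same computation with no shift gives
\begin{equation}\label{eq:V}
\sum_lV(\eta^l)\ge\sum_kV(\eta^{(k)})
\end{equation}
when $V$ is normalized. Affine functions contribute equally to the two sides, so \eqref{eq:V} holds for every attractive $V$. Let $F_l$ and $G$ be the summands of $Z(f^l)$ and $Z(0)$. By \eqref{eq:key} and \eqref{eq:V} they satisfy the hypothesis of Lemma \ref{lem:sort}, which gives the claim.
\end{proof}

\section{Final comments}

\noindent The added energy $U$ enters the Peierls bounds only through its symmetries and \eqref{eq:V}, which is why no decay or smallness is needed. Neither of our two assumptions can be dropped. A strong staggered field is attractive but not translation invariant, and it removes the transition. Translation invariant repulsion is the subject of \cite{BCK}.

We do not know whether $\ln3$ can be replaced by $\ln(1+\sqrt2)$ in Theorem \ref{thm:plane}, which would mean that attraction never lowers the critical temperature. Nor do we know whether reflection invariance is needed in Theorem \ref{thm:1d}.

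\appendix

\section{Proof of Lemma \ref{lem:sort}}\label{app:sort}

\noindent It is enough to show that the hypothesis is preserved when all the functions are summed over the occupation of one site $x$. An integration by parts gives, for $a,b>0$,
\begin{equation}\label{eq:logmax}
\ln(a+b)=\int_0^\infty\ln\max(at,b)\,\frac{dt}{(1+t)^2}.
\end{equation}
Fix configurations $\xi^1,\dots,\xi^n$ on the other sites. Given $t>0$, let $s^l\in\{0,1\}$ maximize $t^sF_l(\xi^l,s)$, where $s$ is the occupation of $x$. Sorting acts site by site and $\sum_ls^l=\sum_ks^{(k)}$, so the hypothesis yields
\[
\prod_l\max_st^sF_l(\xi^l,s)\le\prod_kt^{s^{(k)}}G(\xi^{(k)},s^{(k)})\le\prod_k\max_st^sG(\xi^{(k)},s).
\]
Taking logarithms and using \eqref{eq:logmax}, we obtain
\[
\prod_l\sum_sF_l(\xi^l,s)\le\prod_k\sum_sG(\xi^{(k)},s),
\]
as required. \qed

\section{Proof of Theorem \ref{thm:drude}}\label{app:drude}

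\noindent Let $T_A$ be the restriction of $T$ to $A$. The trace in \eqref{eq:drude} equals $\prod_\omega(2\sinh(\beta\omega/2))^{-1}$, where the $\omega^2$ are the eigenvalues of $1+T_A$. With $t_n=(1+(2\pi n/\beta)^2)^{-1}$, the product formula for $\sinh$ gives
\begin{equation}\label{eq:mats}
H(A)=\frac{\nu|A|}\beta\ln\big(2\sinh(\beta/2)\big)+\frac1{2\beta}\sum_{n\in\Zz}\ln\det(1+t_nT_A).
\end{equation}

For $0<t\le1$ the matrix $K=1+tT$ is positive definite. Given distinct $x,y\notin A$, let $\Sigma$ be the Schur complement of $K_A$ in $K_{A\cup\{x,y\}}$, and let $C=\Sigma_{xx}^{-1/2}\Sigma_{xy}\Sigma_{yy}^{-1/2}$. Then
\begin{equation}\label{eq:schur}
D_{xy}\ln\det K_A=\ln\frac{\det\Sigma}{\det\Sigma_{xx}\det\Sigma_{yy}}=\ln\det(1-C^{\top}C)\le-\|C\|^2 .
\end{equation}
This is a quantitative form of the Hadamard--Fischer inequality, and it shows that $H$ is attractive.

Let now $x,y$ be nearest neighbours and $t\le t_*:=\min\{1,a_0/(4b_0^2)\}$. As $a_0\le b_0$, we have $tb_0\le1/4$ and $\|K_A^{-1}\|\le2$. Since $\Sigma_{xx},\Sigma_{yy}\le1$,
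\[
\|C\|\ge\|\Sigma_{xy}\|=\|tT_{xy}-t^2T_{xA}K_A^{-1}T_{Ay}\|\ge ta_0-2t^2b_0^2\ge ta_0/2 .
\]
For $\beta\ge1$, at least $\beta$ integers $n$ satisfy $t_*^{-1/2}\le2\pi n/\beta\le t_*^{-1/2}+4\pi$, and they all have $t_n\le t_*$. By \eqref{eq:mats} and \eqref{eq:schur},
\[
D_{xy}H(A)\le-2J,\qquad J:=\frac{a_0^2}{16}\Big(1+(t_*^{-1/2}+4\pi)^2\Big)^{-2},
\]
for every $A$. On the other hand $D_{xy}|\eta_x-\eta_y|=-2$. Hence
\[
U=H-J\sum_{\langle x,y\rangle}|\eta_x-\eta_y|
\]
is attractive and translation invariant, and Theorem \ref{thm:main} applies with the nearest neighbour core of strength $J$. \qed

\end{document}
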